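\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}

\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fU}{\mathfrak U}
\newcommand{\hot}{\widehat{\otimes}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Moduli of isocrystals without liftings and deformation to $F$-isocrystals}
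\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the rigid analytic moduli space of isocrystals on a smooth projective variety over a finite field, without assuming that the variety lifts. We prove that every semisimple convergent isocrystal deforms in this space to an $F$-isocrystal.
\end{abstract}

{\bf Contents}

\medskip

\S\ref{s:0}. Introduction.

\S\ref{s:lat}. Lattices.

\S\ref{s:fam}. A complete family.

\S\ref{s:cur}. Restriction to a curve.

\S\ref{s:mod}. The moduli space.

\S\ref{s:per}. Periodic points.

\S\ref{s:cpl}. Complements.

\section{Introduction}\label{s:0}

Let $X$ be a smooth projective variety over a finite field, with Frobenius $F$. For curves, Deligne \cite{De} proposed to regard $F$-isocrystals as the periodic points of a map $V$, induced by $F^*$, on a $p$-adic moduli space. Abe and Yu \cite{AY} carried this out for every $X$ which lifts to characteristic $0$, using connections on the lifting, and proved a Lefschetz formula for $V$. They ask (\cite{AY} 1.2.1) whether the construction is possible without a lifting, and whether the formula then persists.

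We answer the first question. For every $X$ with a rational point and every $p$, the semisimple isocrystals of a given rank have a rigid analytic coarse moduli space $M$, and $F^*$ induces a map $V:M\to M$ with relatively compact image (Theorem \ref{main1}). We then prove that every non-empty closed analytic subset of $M$ stable under a power of $V$ contains a periodic point. Consequently every semisimple convergent isocrystal lies on an irreducible component of $M$ which contains an $F$-isocrystal (Theorem \ref{main2}). This is a crystalline analogue of the theorem of Simpson \cite{Si1} that complex local systems deform to variations of Hodge structure. The existence of periodic points does not follow from a Lefschetz formula, whose terms may cancel.

In Section 2, we review Frobenius descent and semistable lattices. In Section 3, we put all semistable lattices in one family over an affinoid. In Section 4, we show that a semisimple isocrystal is determined by its restriction to a curve. In Section 5, we obtain $M$ from a closed subset of the moduli space of that curve. Section 6 contains a fixed point theorem for polarized analytic maps and its application to $V$. In Section 7, we give comments and say what is not done here.

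For liftable $X$, moduli stacks of isocrystals are constructed by Oh and Shimizu \cite{OS}, and Frobenius structures on rigid connections by Esnault and Groechenig \cite{EG}. Langton's method was applied to crystals by Esnault and Shiho \cite{ES}. For projective varieties, the fixed point theorem is due to Fakhruddin \cite{Fa}, by a different method. Our use of commutators in its proof follows the proof of the trace formula modulo $p$ by Anderson \cite{An}.

\section{Lattices}\label{s:lat}

\begin{para}
Let $k=\mathbb F_q$ with $q=p^m$, $W=W(k)$ and $K=W[1/p]$. Let $X$ be a smooth projective geometrically connected $k$-scheme of positive dimension, with a very ample line bundle $\cO(1)$ and a point $x\in X(k)$. Let $F:X\to X$ be the $q$-th power map.

A {\it coefficient ring} is a Noetherian $p$-adically complete $W$-algebra. It is {\it admissible} if it is flat and topologically of finite type. The letter $L$ denotes a complete discretely valued extension of $K$, with integers $O_L$, uniformizer $\pi$ and residue field $\tilde L$. Points of rigid spaces are $\bar K$-points unless a field is specified.
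\end{para}

\begin{para}\label{level}
Let $\fU$ be a smooth formal lifting of an affine open subset of $X$, with coordinates $t_i$. Write $\partial^{[n]}=\partial^n/n!$. Let $D(\fU)$ be Berthelot's $p$-adically complete ring of differential operators of level $m$. It is generated by functions and the $\partial_i^{[p^j]}$ with $j\leq m$. The Taylor series $\sum_n(f^*t-g^*t)^n\partial^{[n]}$ attached to two congruent maps $f,g$ converges at this level and is $\equiv 1$ modulo $p$. This holds for all $p$, because $m\geq 1$.

A {\it module of level $m$} over a coefficient ring $R$ assigns to each $\fU$ a finite $\cO(\fU)\hot R$-module with a compatible $R$-linear action of $D(\fU)$. It assigns transitive pull-back isomorphisms to the maps lifting inclusions, and the isomorphisms for two liftings differ by the Taylor series (\cite{Be} 2.1). It is {\it quasi-nilpotent} if the $\partial_i^{[q]}$ are nilpotent modulo $p$.

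A {\it crystal} over $R$ is defined in the same way, with integrable connections whose $\partial_i$ are nilpotent modulo $p$. A module of level $m$ is in particular a crystal. An $R$-flat object of either kind is called a {\it family}, and a family over $O_L$ is called a {\it lattice}.
\end{para}

\begin{para}\label{descent}
We use Frobenius descent (\cite{Be} 2.3). The functor $F^*$ is an equivalence from crystals over $R$ to quasi-nilpotent modules of level $m$. If $pR=0$, it is an equivalence from all coherent sheaves with integrable connection on $X_R$ to all modules of level $m$. We denote the inverse by $G\mapsto G^\flat$. Then $G$ is quasi-nilpotent if and only if $G^\flat$ has nilpotent $p$-curvature.
\end{para}

\begin{para}\label{isoc}
An {\it isocrystal} is a crystal over $O_L$ up to isogeny, where $L$ is finite over $K$ and may be enlarged. On each $\fU$ it gives a vector bundle with connection on the generic fiber. We call $E$ an {\it $F$-isocrystal} if $F^{n*}E\cong E$ for some $n\geq 1$.

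(1) On isocrystals, $F^*$ is fully faithful by \ref{descent}, since the connection determines the action of $D(\fU)$ on a lattice. Every subobject of $F^*E$ comes from a subobject of $E$, by the theorem of Ogus that horizontal submodules of a Frobenius pull-back descend (\cite{Ka} Theorem 7.1). Hence $F^*$ commutes with the semisimplification $E\mapsto E^{ss}$ and is injective on isomorphism classes.

(2) For a family of crystals $E$, the family $F^{n*}E$ has level $mn$. So its Taylor series converge on open discs of radius $\eta_n=|p|^{1/(q^n(p-1))}$. An isocrystal is {\it convergent} if its Taylor series converge on open discs of radius $1$. Convergent isocrystals are stable under subquotients and extensions, and $F^*$ is an auto-equivalence of their category (\cite{Og}).
\end{para}

\begin{para}\label{chern}
By a theorem of Bhatt (\cite{Bh} Theorem 5.6 and its corollary), the reduction of a $p$-torsion free coherent crystal has vanishing crystalline Chern classes. Hence for a lattice $G$ of rank $r$ with $L$ finite, the sheaf $G/\pi$ has degree $0$ and the Hilbert polynomial of $\cO^r$. In level $m$ the same holds for $(G/\pi)^\flat$. We call $G$ {\it semistable} if $G/\pi$ is torsion free and has no subobject of positive degree.
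\end{para}

\begin{lem}\label{langton}
(Cf. \cite{ES}.) If $L$ is finite over $K$, every lattice over $O_L$ is isogenous to a semistable lattice of the same kind.
\end{lem}

\begin{proof}
Let $G_0$ be its double dual, so that $G_0/\pi$ is torsion free. If $G_n$ is not semistable, let $N_n\subset G_n/\pi$ be the maximal destabilizing subobject, $N'_n$ the quotient, and $G_{n+1}$ the kernel of $G_n\to N'_n$. We have an exact sequence
$$0\to N'_n\to G_{n+1}/\pi\to N_n\to 0.$$
So the slope of $N_{n+1}$ is at most that of $N_n$, with equality only if $N_{n+1}\cap N'_n=0$.

Assume the process does not stop. Then the slopes, and afterwards the ranks, become constant. The $N'_n$ then form an increasing sequence inside a common double dual. After renumbering, all $N'_n\to N'_{n+1}$ are isomorphisms. Hence $G_0/G_n$ is flat over $O_L/\pi^n$, and $\varprojlim G_0/G_n$ is a lattice whose reduction $N'_0$ has negative degree. This contradicts \ref{chern}.
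\end{proof}

\section{A complete family}\label{s:fam}

\begin{para}
Fix $r\geq 1$. Let $\cS$ be the stack over $k$ of slope semistable torsion free sheaves with integrable connection on $X$, with the Hilbert polynomial of $\cO^r$. It is algebraic and of finite type (\cite{La1}, \cite{La2}). Choose a smooth surjection $\Spec A\to\cS$ with $A$ of finite type. Applying $F^*$ gives a family $N$ of level $m$ over $A$.

Let $\fo$ be a discrete valuation ring with fraction field $\tilde L$. An $L$-point of an affinoid is {\it $\fo$-integral} if the values of all power-bounded functions have residues in $\fo$. It is enough to test this on an admissible model.
\end{para}

\begin{prop}\label{complete}
There are an admissible $B$, a homomorphism $A\to (B/p)_{\rm red}$, and a family $\cG$ of level $m$ over $B$ lifting the pull-back of $N$, with the following properties. Put $Q=\Sp B[1/p]$.

(1) For each finite $L$ there is a finite $L'/L$ such that every semistable lattice of level $m$ and rank $r$ over $O_L$ becomes isomorphic to $\cG_z$ for some $z\in Q(L')$.

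(2) Let $L$ and $\fo$ be arbitrary, and let $z\in Q(L)$ with $\cG_z$ quasi-nilpotent. Then there are a finite extension $(L',\fo')$ of $(L,\fo)$ and an $\fo'$-integral $z'\in Q(L')$ with $\cG_{z'}\cong\cG_z\otimes O_{L'}$.
\end{prop}

We prove this in \ref{Lambda}--\ref{endfam} by the method of Kuranishi. In \ref{split} and \ref{kura} we treat each connected component of $\Spec A$ separately.

\begin{para}\label{Lambda}
Cover $X$ by finitely many affines $U_i$ with coordinates. For non-empty sets of indices $J\subset I$, choose liftings $\fU_I$ of $U_I=\bigcap_{i\in I}U_i$ and liftings $\fU_I\to\fU_J$ of the inclusions. Systems of $D(\fU_I)$-modules $G_I$, with maps $G_J\to G_I$ which are transitive up to the Taylor series, are the modules over a $W$-algebra
$$\Lambda=\bigoplus_{J\subset I}D(\fU_I)\,e_{IJ}.$$
Modulo $p$ the Taylor series disappear. The modules of level $m$ over $R$ are the $\Lambda\hot R$-modules such that each $G_I$ is finite over $\cO(\fU_I)\hot R$ and is the pull-back of $G_J$ for $J\subset I$. By Nakayama's lemma these conditions are preserved by flat deformation.
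\end{para}

\begin{lem}\label{ext}
Let $G,G'$ be families of level $m$ over $R$, with $pR=0$. Then $G$ has a finite resolution by finitely generated projective $\Lambda\otimes R$-modules, and the groups $\operatorname{Ext}^i_{\Lambda\otimes R}(G,G')$ are finite over $R$.
\end{lem}

\begin{proof}
Put $D_J=D(\fU_J)\otimes R$. It is Noetherian. The module $G_J$ has finite projective dimension over it, by Frobenius descent and the Spencer resolution. Since $D_I$ is flat over $D_J$, the induced module $(\Lambda\otimes R)e_{JJ}\otimes_{D_J}G_J$ has finite projective dimension. These induced modules, placed in degree $1-|J|$, form a resolution of $G$. Indeed the $I$-component is $G_I$ tensored with the chain complex of the simplex $I$.

This proves the first statement and gives a spectral sequence from $H^a(X_R,\mathcal Ext^b_D(G,G'))$ to the Ext groups. The sheaves $\mathcal Ext^b_D(G,G')$ are coherent over the central subring $\cO_X^{pq}\otimes R$, and $X$ is proper.
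\end{proof}

\begin{para}\label{split}
Let $(\Pi,d)$ be such a resolution of $N$, and let $\fg$ be its complex of endomorphisms, with differential $\delta=[d,\;]$. We claim that there are a free $A$-module $\Phi$ and maps
$$\iota:\Phi\to\fg^1,\qquad \kappa:\fg^2\to\Phi,\qquad \alpha:A^s\to\fg^1\quad(s<\infty)$$
such that
$$\kappa\delta\iota=1,\qquad \operatorname{Ker}(\kappa\delta)=\delta\fg^0+\alpha(A^s).$$
Both equalities persist after any base change.

The complex $\fg$ is bounded, with projective terms and finite cohomology (\ref{ext}). So it is homotopy equivalent to a bounded complex of finite projective modules. The mapping cylinder shows that $\fg^1/\delta\fg^0$ is the quotient of (finite)$\,\oplus\,$(projective) by a finite submodule. A projective $A$-module is finite or free (\cite{Ba}). Hence $\fg^1/\delta\fg^0=\Phi_0\oplus\Phi$ with $\Phi$ free and $\Phi_0$ finite, and $\Phi_0$ can be made to contain any given finite submodule.

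A homotopy gives $h:\fg^2\to\fg^1$ such that $h\delta-1$ has finitely generated image on $\fg^1/\delta\fg^0$. Take $\Phi_0$ containing this image. Let $\kappa$ be $h$ followed by the projection to $\Phi$, let $\iota$ lift $\Phi$, and let $\alpha$ lift generators of $\Phi_0$. This proves the claim.
\end{para}

\begin{para}\label{kura}
Write $A$ as a quotient of a polynomial ring over $W$, and let $\tilde A$ be the completion along the kernel. Lift the graded module $\Pi$ and the maps $d,\iota,\kappa,\alpha$ to $\tilde A$, completing all modules. Let $\fa$ be the kernel of $\tilde A[[u_1,\dots,u_s]]\to A$. Since $\kappa\delta\iota\equiv 1$, the contraction principle gives a unique $c\equiv 0 \bmod \fa$ such that
$$d_u:=d+\alpha(u)+\iota(c)\quad\text{satisfies}\quad \kappa(d_u^2)=0.$$
Let $B_0$ be the quotient of $\tilde A[[u]]$ by the coordinates of $d_u^2$. Let $B$ be the $p$-adic completion of the subring $B_0[\fa^2/p]$ of $B_0[1/p]$. It is admissible, and $\fa$ is topologically nilpotent in it. Over $B$, the complex $(\Pi,d_u)$ lifts a resolution of a flat module. So it resolves a family $\cG$.

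Let $G$ be a lattice over $O_L$, with an isomorphism $G/p\cong N\otimes O_L/p$ for some $a:A\to O_L/p$. We claim that $G\cong\cG_z$ for a point $z$ such that $B$ and $A$ have the same image in $\tilde L$.

Lift $a$ to $\tilde A\to O_L$. By flatness, $G$ is resolved by $(\Pi,d')$ for some $d'\equiv d \bmod p$. Assume $d'=d_u+p^n\xi$ with $u\in pO_L^s$ and $n\geq 1$. This holds for $u=0$ and $n=1$. From $\kappa(d'^2)=\kappa(d_u^2)=0$ we get $\kappa\delta\xi\equiv 0$, so $\xi\equiv\delta v+\alpha(u') \bmod p$. Conjugate $d'$ by $1+p^nv$ and replace $u$ by $u+p^nu'$. Then $d'\equiv d_u \bmod p^{n+1}$.

In the limit, $d'$ is conjugate to some $d_u$. This gives $B_0\to O_L$ sending $\fa$, and therefore $\fa^2/p$, into $pO_L$. The claim follows.
\end{para}

\begin{para}\label{endfam}
We finish the proof of \ref{complete}. If $(G/\pi)^\flat$ comes from a point $A\to\tilde L$, then by smoothness this point lifts to $a:A\to O_L/p$ as in \ref{kura}. For finite $L$, the stack $\cS$ has finitely many $\tilde L$-points up to isomorphism, and they all lift to $\Spec A$ over one finite extension. This proves (1).

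In (2), $(\cG_z/\pi)^\flat$ has nilpotent $p$-curvature. So a coherent extension to $X_\fo$ generates a coherent sheaf under the connection. By Langton's theorem for connections (\cite{La2} Section 5), its double dual can be modified to have a semistable closed fiber. The resulting $\fo$-point of $\cS$ lifts to $A\to\fo'$ for an \'etale local extension $\fo'$. Apply \ref{kura} over the corresponding unramified extension $L'$.
\end{para}

\begin{lem}\label{H0}
There is a finite $B$-module $H$ such that, for finite $B$-modules $P$, the module of horizontal sections of $\cG\otimes P$ is functorially $\Hom_B(H,P)$.
\end{lem}

\begin{proof}
Lift a resolution \ref{ext} of the unit object from $k$ to $W$, and apply $\Hom_\Lambda(\;,\cG)$. We get a bounded complex of flat $p$-adically complete $B$-modules in degrees $\geq 0$. It is perfect modulo $p$ by \ref{ext}, hence perfect. Represent it by finite projective modules $P^0\to P^1\to\cdots$, and let $H$ be the cokernel of $(P^1)^\vee\to(P^0)^\vee$.
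\end{proof}

\section{Restriction to a curve}\label{s:cur}

Let $C\subset X$ be a curve through $x$ obtained by successive smooth hypersurface sections ($C=X$ if $\dim X=1$). Such sections exist in all large degrees (\cite{Po}). Lift $(C,x)$ to a pointed smooth projective curve $(\cC,x)$ over $W$. A family over an admissible $R$ restricts to a vector bundle with relative connection on $\cC_K\times\Sp R[1/p]$.

\begin{prop}\label{lef}
The restriction of isocrystals from $X$ to $C$ is fully faithful, and every subobject of $E|_C$ extends to a subobject of $E$.
\end{prop}

For convergent isocrystals this is the Lefschetz theorem of Lazda and P\'al \cite{LP}. We reduce to their theorem in \ref{limit}--\ref{sub}.

\begin{para}\label{limit}
Let $E$ be an isocrystal, and take $Q$ for its rank $r$. By \ref{langton} and \ref{complete} (1), $F^{n*}E$ is isogenous to $\cG_{z_n}$ with $z_n\in Q(L')$, for all $n\geq 1$ and one finite $L'$. The set $Q(L')$ is compact. Let $z$ be a limit point of $(z_n)$. We show that $\cG_z$ is convergent.

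Take a basis of $\cG$ near the generic point of $X$ and the reduction of $z$. By the theorem of Dwork and Robba (\cite{DGS} IV.3), if an integral connection of rank $r$ has generic radius of convergence at least $\eta$, the matrix of $\partial_i^{[s]}$ has norm at most $s^{r-1}\eta^{-s}$. This holds at $z_n$ with $\eta=\eta_n$. In the limit it holds at $z$ with $\eta=1$.

It follows that the restrictions of $\cG$ to the infinitesimal neighborhoods of $z$ in $Q$ are convergent isocrystals too.
\end{para}

\begin{para}
We prove the full faithfulness. It is enough to compare the horizontal sections of an arbitrary $E$. Over $Q$, horizontal sections on $X$ and on $\cC_K$ are represented as in \ref{H0} by finite modules $H_X$ and $H_C$. Restriction gives $H_C\to H_X$. By \cite{LP} and \ref{limit}, this is an isomorphism after completion at $z$. Hence it is an isomorphism near $z$, and so at some $z_n$. Now use \ref{isoc} (1).
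\end{para}

\begin{para}\label{sub}
Next let $E'\subset E|_C$ be a subobject of rank one. Let $Q'\to Q$ be the space of horizontal line subbundles of $\cG|_C$. It is proper, being closed in a Quot scheme. So the points $w_n\in Q'(L')$ defined by $F^{n*}E'$ have a limit point $w$, lying over a point $z$ as in \ref{limit}. By \cite{LP}, the line bundle at $w$ extends to an isocrystal $E_w$ on $X$.

Near $w$, divide the universal line bundle by $E_w|_C$ and take the logarithm in the group of line bundles with connection on $\cC_K$. We get an analytic map $\ell$ with values in $H^1_{\rm crys}(C)\otimes L'$. Over each infinitesimal neighborhood of $w$, the universal subbundle extends to $X$ by \cite{LP}, and the extension is a deformation of $E_w$. Thus $\ell$ has values in the image of $H^1_{\rm crys}(X)\otimes L'$ to infinite order at $w$, and hence near $w$.

Small classes in $H^1_{\rm crys}(X)\otimes L'$ exponentiate to crystals of rank one. So for some $n$, $F^{n*}E'$ is the restriction of an isocrystal on $X$. Its inclusion into $F^{n*}E|_C$ extends by the full faithfulness. By \ref{isoc} (1), $E'$ extends.

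If $E'$ has rank $s$, extend $\wedge^sE'$ to $E_1\subset\wedge^sE$. The kernel of $E\to E_1^{\vee}\otimes\wedge^{s+1}E$ then extends $E'$. This completes the proof of \ref{lef}.
\end{para}

\begin{lem}\label{nil}
Fix $r$ and $Q$. If the successive degrees defining $C$ are large, the following holds for all points $z$ of $Q$. If the semisimplification of $\cG_z|_C$ is $F^*$ of an isocrystal, then $\cG_z$ is quasi-nilpotent.
\end{lem}

\begin{proof}
The fibers of $N$ form a bounded family, so their non-locally-free loci lie in hypersurface sections of bounded degree. For large degrees, $C$ lies in none of these.

Let $\Omega'$ denote the pull-back of $\Omega^1$ by the $p$-th power map. For large degrees, the maps
$$H^0(X,\operatorname{Sym}^i\Omega'_X)\to H^0(C,\operatorname{Sym}^i\Omega'_C)\qquad(1\leq i\leq r)$$
are injective. Indeed, for one section $Y$ of degree $e$, it suffices that $\operatorname{Sym}^i\Omega'_X(-e)$ and $\operatorname{Sym}^{i-1}\Omega'_X(-pe)|_Y$ have no sections. This follows from the lemma of Enriques--Severi--Zariski.

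By the hypothesis, $\partial^{[q]}$ is topologically nilpotent on the semisimplification of $\cG_z|_C[1/p]$, and hence on $\cG_z|_C[1/p]$. Since $\cG_z$ is free near the generic point of $C$, the restriction of $(\cG_z/\pi)^\flat$ to $C$ has nilpotent $p$-curvature there. The coefficients of the characteristic polynomial of the $p$-curvature of $(\cG_z/\pi)^\flat$ are sections of $\operatorname{Sym}^i\Omega'_X$ which restrict to $0$ on $C$. So they vanish.
\end{proof}

From now on, $r$ and $Q$ are fixed and $C$ is as in \ref{nil}.

\section{The moduli space}\label{s:mod}

We call a quasi-compact separated rigid space {\it convex} if it has a formal model whose reduced special fiber is proper over an affine $k$-scheme. For a quasi-compact open $Z'\subset Z$, we write $Z'\Subset Z$ if $Z'$ is covered by finitely many affinoids, each relatively compact over $K$ in an affinoid open subset of $Z$. Both notions are preserved by pull-back along finite morphisms.

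\begin{thm}\label{main1}
There is a separated seminormal rigid space $M$ over $K$ whose points are the isomorphism classes of semisimple isocrystals of rank $r$ on $X$, with the following properties.

(1) For a family $E$ of crystals of rank $r$ over an admissible $R$ with $T=\Sp R[1/p]$ seminormal, the map $t\mapsto E_t^{ss}$ is a morphism $T\to M$.

(2) A map from the points of $M$ to those of a separated rigid space is a morphism if its composites with all the maps in (1) are morphisms.

(3) The map $E\mapsto F^*E$ is an injective morphism $V:M\to M$. There is an admissible covering of $M$ by convex open subsets $M_2\Subset M_3\Subset\cdots$, and $V(M)\subset M_{j_0}$ for some $j_0$.
\end{thm}

By (1) and (2), $M$ depends only on $X$ and $r$. The proof is given in \ref{curve}--\ref{endmod}, after two lemmas. The second is an analogue of Kuhlmann's theorem on semi-proper holomorphic maps.

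\begin{lem}\label{vdesc}
Let $T\to Y$ be a quasi-compact morphism of rigid spaces, surjective on points, with $Y$ seminormal. A morphism from $T$ to a separated rigid space which is constant on the fibers factors through $Y$.
\end{lem}

\begin{proof}
On adic spaces, the image of $T$ is closed in the constructible topology, in which the classical points are dense. So $T\to Y$ is a $v$-cover, and the morphism descends to the diamond of $Y$. The functor from seminormal rigid spaces to diamonds is fully faithful (\cite{SW} 10.2.3).
\end{proof}

\begin{lem}\label{closed}
Let $g:\Sp S\to\Sp R$ be a morphism of affinoids. Assume that whenever $z$ is an $L$-point with $g(z)$ $\fo$-integral, there are a finite extension $(L',\fo')$ and an $\fo'$-integral $L'$-point $z'$ with $g(z')=g(z)$. Then the image of $g$ is Zariski closed.
\end{lem}

\begin{proof}
The hypothesis is stable under finite extension of $K$ and under base change to quotients of $R$. We may assume that $S$ is reduced and $R\subset S$. Let $S'\subset S$ be the closed $R$-subalgebra of functions whose value at each $L$-point $z$ depends only on $g(z)$.

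We first show that $S'$ is finite over $R$. After enlarging $K$, with uniformizer $\varpi$, the ring $S^\circ/\varpi$ is reduced (\cite{BLR}). Each of its generic points gives an $L$-point $z$ such that $\tilde L$ is the residue field of that point. Let $b\in S'^\circ$. If $\fo$ contains the image of $R^\circ$, then $b(z)=b(z')$ has residue in $\fo$. So this residue lies in the integral closure of the image of $R^\circ$ in $\tilde L$, which is finite over $R^\circ$. Hence $S'^\circ/\varpi$ is finite over $R^\circ$, and so is $S'^\circ$ by completeness.

Now let $a,h\in R$ with $h^n=ab$ for some $b\in S$. The function $hb$ equals $h^{n+1}/a$ where $a\neq 0$ and vanishes where $a=0$. So it lies in $S'$. Multiplying an integral equation for $hb$ by a power of $a$, we find that a power of $h$ lies in $aR$. Thus $(R/a)_{\rm red}\to(S/a)_{\rm red}$ is injective. Apply this successively to generators of a maximal ideal of $R$. The corresponding fiber is non-empty.
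\end{proof}

\begin{para}\label{curve}
Let $\cM=\cR/\!/GL_n$ be the quasi-projective $W$-scheme of semistable connections of rank $r$ and degree $0$ on $\cC$ (\cite{Si2}, \cite{La2} Theorem 1.1). The map $[\cR/GL_n]\to\cM$ is universally closed, and each invariant function on $\cR_k$ has a power which descends to $\cM_k$ (\cite{Al}). So the characteristic polynomial of the $p$-curvature gives functions $h_1,\dots,h_e$ on $\cM_k$ whose zero set $\cM_0$ is the nilpotent locus. It is proper, by the argument in \ref{endfam}.

Let $U$ be the seminormalization of the tube of $\cM_0$. Let $T$ be the tube of the nilpotent locus of $\cR_k$. Then $T$ is covered by affinoids carrying families of crystals on $C$. Its map to the tube of $\cM_0$ is quasi-compact, and it is surjective on points by the universal closedness. With \ref{langton}, this shows that the points of $U$ are the semisimple isocrystals of rank $r$ on $C$. We replace $T$ by its seminormalization.

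For $j\geq 2$, let $U_j\subset U$ be defined by $|h_i|^j\leq|p|$, using local lifts of the $h_i$. Before seminormalization, it has a formal model obtained by adjoining the $h_i^j/p$. These functions are well defined on the reduced special fiber and embed it as a closed subscheme of $\cM_0\times\mathbb A^e$. So $U_j$ is convex. Since $\cM_0$ is proper, its tube is open in the Berkovich space of a projective closure of $\cM_K$. In this tube $U_{j+1}$ is a neighborhood of $U_j$. So $U_j\Subset U_{j+1}$.
\end{para}

\begin{para}\label{VU}
By \ref{vdesc} applied to $T\to U$, the functor $F^*$ defines a morphism $V:U\to U$ (cf. \cite{AY}). It is injective by \ref{isoc} (1). By \ref{complete} for $C$, the set $V(U)$ lies in the image of a morphism from an affinoid to $\cM_K^{\rm an}$ which sends all points into the tube of $\cM_0$. By the maximum principle, $V(U)\subset U_{j_0}$ for some $j_0$.
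\end{para}

\begin{para}\label{endmod}
We prove \ref{main1}. By \ref{lef}, restriction identifies the semisimple isocrystals of rank $r$ on $X$ with a subset $Z$ of $U$. We show that $Z$ is closed analytic.

Let $f:Q\to\cM_K^{\rm an}$ classify $\cG|_C$. For an affinoid open $Y\subset U$, consider the reduced affinoid
$$I=\{(y,z)\in Y\times Q\;|\;V(y)=f(z)\}.$$
By \ref{nil}, $\cG_z$ is quasi-nilpotent at all points of $I$. This is a closed condition on the special fiber of an admissible model of $I$, and every closed point of that fiber is the reduction of a point. So the pull-back of $\cG$ to the model is quasi-nilpotent. By \ref{descent} it is $F^*E$ for a family of crystals $E$. Since $V$ is injective, $(E_{(y,z)}|_C)^{ss}=y$. Together with \ref{langton} and \ref{complete} (1), this shows that the image of $I\to Y$ is $Z\cap Y$.

Let $(y,z)$ be an $L$-point of $I$ with $y$ $\fo$-integral. Take $z'$ as in \ref{complete} (2). Then $f(z')=f(z)$, so $(y,z')$ is an $\fo'$-integral point of $I$. By \ref{closed}, $Z\cap Y$ is Zariski closed.

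Let $M$ be the seminormalization of $Z$, and let $M_j$ be the inverse image of $U_j$. Restriction to $C$ gives (1). Lemma \ref{vdesc}, applied to the seminormalizations of the maps $I\to Z\cap Y$, gives (2). Finally (3) follows from \ref{curve} and \ref{VU}.
\end{para}

\section{Periodic points}\label{s:per}

The periodic points of $V$ on $M$ are the semisimple $F$-isocrystals of rank $r$.

\begin{thm}\label{main2}
(1) Let $Z\subset M$ be a non-empty closed analytic subset with $V^n(Z)\subset Z$ for some $n\geq 1$. Then $Z$ contains an $F$-isocrystal.

(2) Every semisimple convergent isocrystal of rank $r$ lies on an irreducible component of $M$ which contains an $F$-isocrystal. The same holds for $F^{n*}E$, for every $E\in M$ and all $n\geq n_0(X,r)$.
\end{thm}

This is deduced from the following two propositions, whose proofs are given afterwards.

\begin{prop}\label{pol}
There are a very ample line bundle $\Theta$ on $\cM_K$ and $a\geq 0$ such that $\lambda=V^{a*}\Theta$ satisfies $V^*\lambda\cong\lambda^q$ on $U$.
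\end{prop}

\begin{prop}\label{fix}
Let $Z$ be a non-empty convex rigid space, and let $f:Z\to Z$ factor through some $Z'\Subset Z$. Let $g:Z\to\mathbb P^N$ be injective on points, and put $\lambda=g^*\cO(1)$. If $f^*\lambda\cong\lambda^d$ with $d\geq 2$, then $f$ has a periodic point.
\end{prop}

\begin{para}
We prove \ref{main2}. For (1), apply \ref{fix} to $Z\cap M_{j_0+1}$, which contains $V^n(Z)$. Take $f=V^n$ and $d=q^n$, and let $g$ be $V^a$ followed by the embedding given by $\Theta$.

For (2), let $\Sigma$ be the finite set of irreducible components of $M$ which meet $M_{j_0}$. Choose $\tau:\Sigma\to\Sigma$ with $V(Y)\subset\tau(Y)$. For $n>|\Sigma|$, every point of $V^n(M)$ lies on a component which is periodic under $\tau$, and (1) applies to that component. Semisimple convergent isocrystals lie in every $V^n(M)$, by \ref{isoc} (2).
\end{para}

\begin{para}\label{glue}
We prove \ref{pol} in \ref{glue}--\ref{endpol}. Let $g_C$ be the genus of $C$. For a family $E$ of connections on $\cC_K$, put
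$$\Theta_1(E)=\det R\Gamma(\cC_K,E)^{-1}\otimes(\det E_x)^{1-g_C},$$
where $R\Gamma$ is coherent cohomology. The linearization used to construct $\cM$, for the polarization $\cO(x)$, is a positive power of $\Theta_1$. So a power of $\Theta_1$ descends to a very ample line bundle on $\cM_K$.

Let $t$ be a parameter on the residue disc of $x$. For $\rho<1$ in $|\bar K^\times|$, let $Y_\rho$ be the complement of $\{|t|<\rho\}$ in $\cC_K$, and put $D_\rho=\{|t|\leq\rho\}$ and $S_\rho=\{|t|=\rho\}$. Choose an overconvergent lifting $\varphi$ of $F$ on $\cC-x$ (\cite{vdP}). For $\rho$ close to $1$ and $\sigma=\rho^{1/q}$, it gives a finite flat map $Y_\sigma\to Y_\rho$ of degree $q$, and
$$\varphi^*t=t^q(1+v),\qquad |v|\leq|p|^{1/2}\quad\text{on }\ \sigma\leq|t|<1.$$

Choose $a$ with $\eta_a>\max(\rho,|p|^{1/2})$. Let $E$ be $F^{a*}$ of a family of crystals on $C$ over an affinoid $T'$. Its Taylor series identify $E$ with $E_x\otimes\cO$ on $D_\rho$. On the residue disc, $F^*E$ is the pull-back by $t\mapsto t^q$, so it is $E_x\otimes\cO$ on $D_\sigma$. The Taylor isomorphism between this pull-back and $\varphi^*E$ converges for $|t|\geq\sigma$. Hence $F^*E$ is obtained by gluing $\varphi^*E$ on $Y_\sigma$ to $E_x\otimes\cO$ on $D_\sigma$, by the horizontal trivialization on $S_\sigma$.
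\end{para}

\begin{para}\label{fred}
Write $\cO(S_\sigma)=H_+\oplus H_-$, where $H_+=\cO(D_\sigma)$ and $H_-$ is the closed span of the negative powers of $t$. Let $\pr$ be the projection to $H_-$. Define
$$\gamma(t^{i+qj})=t^{i+qj}(1+v)^j\qquad(0\leq i<q,\ j\in\mathbb Z).$$
Then $\|\gamma-1\|<1$. So $1,t,\dots,t^{q-1}$ is a basis of $\varphi_*\cO$ on $S_\rho$. Use it to extend $\varphi_*\cO$ to a vector bundle $\cV$ on $\cC_K$, with $\cV(D_\rho)=\gamma H_+$. By \ref{glue}, the complexes $R\Gamma(F^*E)$ and $R\Gamma(E\otimes\cV)$ are given by the two operators
$$\pr,\quad \pr\gamma^{-1}\;:\;\Gamma(Y_\sigma\times T',\varphi^*E)\to E_x\hot H_-.$$

To any given accuracy, the $(1+v)^j$ are approximated by Laurent polynomials of degree bounded independently of $j$. So $\pr\gamma|_{H_+}$ is compact, and hence so is $\pr\gamma^{-1}|_{H_+}$. The operator $\beta=\pr\gamma^{-1}|_{H_-}$ is invertible. Thus $\pr$ and $\beta^{-1}\pr\gamma^{-1}$ differ by a compact operator.

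Such operators have the same index and canonically isomorphic determinant lines, as in \cite{SeW}. Indeed, locally on $T'$, adding finite free modules to the source and target extends them to invertible operators $A_1,A_2$. This trivializes both lines. The resulting isomorphism, corrected by the Fredholm determinant of $A_1^{-1}A_2$, is independent of the choices. We obtain an isomorphism
$$\det R\Gamma(F^*E)\cong\det R\Gamma(E\otimes\cV),$$
compatible with isomorphisms of families and with base change. The case $E=\cO$ gives $\chi(\cV)=\chi(\cO)$, that is, $\deg\cV=(1-q)(1-g_C)$.
\end{para}

\begin{para}\label{endpol}
The divisors of degree $0$ supported in $D_\rho$ give an open subgroup of the compact group $\operatorname{Pic}^0(\cC_K)$. So for some $e\geq 1$, the class $e([\cV]-q[\cO])$ in $K_0(\cC_K)$ is that of a divisor supported in $D_\rho$. Since $E=E_x\otimes\cO$ there, we get
$$\det R\Gamma(E\otimes\cV)^e\cong\det R\Gamma(E)^{qe}\otimes(\det E_x)^{e\deg\cV}.$$
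Hence $\Theta_1(F^*E)^e\cong\Theta_1(E)^{qe}$, functorially in $E$. Take $\Theta=\Theta_1^e$ with $e$ sufficiently divisible.

We now have a trivialization of $V^*\lambda\otimes\lambda^{-q}$ on the space $T$ of \ref{curve}. It is constant on the fibers of $T\to U$. To see this, join a crystal to its semisimplification by the Rees family of a Jordan--H\"older filtration, over the closed unit disc. The trivialization is constant outside the origin by functoriality, and hence constant. By \ref{vdesc}, applied to the total space of the line bundle, it descends to $U$. This proves \ref{pol}.
\end{para}

We prove \ref{fix} in \ref{serre}--\ref{endfix}. Let $\theta_0,\dots,\theta_N$ be the sections of $\lambda$ defining $g$.

\begin{lem}\label{serre}
For a coherent sheaf $\cF$ on $Z$ and $n\gg 0$, the sheaf $\cF\otimes\lambda^n$ is globally generated and has no higher cohomology.
\end{lem}

\begin{proof}
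The map $g$ is quasi-finite. After admissible blow-ups of a model exhibiting the convexity and of $\widehat{\mathbb P}^N$, it extends to a quasi-finite morphism $\mathfrak Z\to\mathfrak P$ (\cite{BL} 5.3). Some $\cO(b)$ with $b>0$ has a model on $\mathfrak P$ which is ample modulo $p$. Its pull-back is a model of $\lambda^b$, ample on $\mathfrak Z_k$. The reduced scheme of $\mathfrak Z_k$ is still proper over an affine scheme, so Serre's theorems hold on $\mathfrak Z_k$. Apply them to $p$-torsion free models of $\cF\otimes\lambda^i$ for $0\leq i<b$, and lift by completeness.
\end{proof}

\begin{para}\label{riesz}
Fix a covering of $Z$ by $c+1$ affinoids, including those which exhibit $Z'\Subset Z$. The \v Cech complex of a vector bundle $\cF$ is a complex of Banach spaces. Let $\bar H^j(\cF)$ be the Hausdorff quotient of $H^j(Z,\cF)$.

The map $f^*:H^j(Z,\cF)\to H^j(Z,f^*\cF)$ comes from a compact map of these complexes. Indeed, restriction to the smaller affinoids covering $Z'$ is compact. We follow it by the pull-back to a refinement of our covering, and then by a continuous homotopy inverse of the refinement map. This inverse exists because closed subspaces of Banach spaces over $K$ have complements (\cite{Se}).

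Thus a homomorphism $u:f^*\cF\to\cF$ gives a compact endomorphism $\psi=uf^*$ of the \v Cech complex. By Riesz theory (\cite{Se}), the complex is the topological direct sum of a finite dimensional complex on which $1-\psi$ is nilpotent and a complex on which $1-\psi$ is invertible. Let $H^j(\cF)_1$ be the cohomology of the first summand. It is the generalized eigenspace for the eigenvalue $1$, both in $H^j(Z,\cF)$ and in $\bar H^j(\cF)$. Short exact sequences of pairs $(\cF,u)$ give long exact sequences of the groups $H^j(\;)_1$.
\end{para}

\begin{lem}\label{trace}
Assume $f$ has no periodic point. If $l$ is large, then $H^j(P)_1=0$ for every finite direct sum $P$ of copies of $\lambda^{-l}$, every $u:f^*P\to P$, and every $j$.
\end{lem}

\begin{proof}
Choose $l_0\geq 0$ such that $\lambda^i$ has no higher cohomology for $i\geq l_0$, and let $l\geq l_0+3(c+1)$. Let $n\geq 1$. Since $g$ is injective, the sections
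$$w_{ii'}=\theta_i\,f^{n*}\theta_{i'}-\theta_{i'}\,f^{n*}\theta_i$$
of $\lambda^{d^n+1}$ have no common zero. So their Koszul complex is exact. We have $l(d^n-1)-(c+1)(d^n+1)\geq l_0$, and cohomology vanishes in degrees $>c$. Hence every section $s$ of $\lambda^{l(d^n-1)}$ is a sum of terms $s'w_{ii'}$ with $s'$ a global section.

On $\bar H^j(\lambda^{-l})$, the operator $s'\theta_i(f^{n*}\theta_{i'})f^{n*}$ is the composite $(s'\theta_if^{n*})\circ\theta_{i'}$. Its trace is therefore that of $s'\theta_i\theta_{i'}f^{n*}$ on $\bar H^j(\lambda^{1-l})$, which is symmetric in $i$ and $i'$. It follows that $sf^{n*}$ has trace $0$ on $\bar H^j(\lambda^{-l})$, for every $s$.

On $\bar H^j(P)$, the operator $\psi^n$ is a matrix with entries of the form $sf^{n*}$. So all powers of $\psi$ have trace $0$. Since $K$ has characteristic $0$, the Fredholm determinant of $\psi$ is $1$, and $1$ is not an eigenvalue.
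\end{proof}

\begin{lem}\label{resol}
For every pair $(\cF,u)$ and $l\gg 0$, there is a surjection of pairs $(P,u')\to(\cF,u)$ with $P$ a finite direct sum of copies of $\lambda^{-l}$.
\end{lem}

\begin{proof}
By \ref{serre} for the kernel of $(\theta_i):\cF^{N+1}\to\cF\otimes\lambda$, we have
$$H^0(\cF\otimes\lambda^{n+1})=\sum_i\theta_iH^0(\cF\otimes\lambda^n)\qquad(n\gg 0),$$
and similarly for $\cO$. Choose a surjection $(\lambda^{-b})^{\oplus s}\to\cF$. By \ref{serre} it is surjective on the sections of all large twists. Compose it with the monomials of degree $l-b$ in the $\theta_i$ to obtain $P\to\cF$. For $l\gg 0$, the map $H^0(P\otimes\lambda^{dl})\to H^0(\cF\otimes\lambda^{dl})$ is then surjective. Since $f^*P$ is a sum of copies of $\lambda^{-dl}$, the composite $f^*P\to f^*\cF\to\cF$ lifts to $P$.
\end{proof}

\begin{para}\label{endfix}
Assume $f$ has no periodic point. Start with $\cF_0=\cO$ and $u=1$. By \ref{resol}, there are exact sequences of pairs $0\to\cF_{i+1}\to P_i\to\cF_i\to 0$ with $P_i$ as in \ref{trace}. Hence
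$$H^0(\cO)_1\cong H^1(\cF_1)_1\cong\cdots\cong H^{c+1}(\cF_{c+1})_1=0.$$
But $H^0(\cO)_1$ contains the constant function $1$. This contradiction proves \ref{fix}.
\end{para}

\section{Complements}\label{s:cpl}

\begin{para}
Call a semisimple isocrystal {\it rigid} if it is an isolated point of $M$. By \ref{main2} (2), a rigid convergent isocrystal is an $F$-isocrystal. There are finitely many of each rank, since they lie in $M_{j_0}$. Here neither a lifting nor a lower bound on $p$ is needed (compare \cite{EG}).
\end{para}

\begin{para}
In \ref{main2} (1), the $F$-isocrystals need not be Zariski dense in $Z$. Let $X$ be an ordinary elliptic curve and $\cC$ its canonical lifting, with invariant differential $\omega$. The connections $(\cO,d+s\omega)$ in $M$ form a closed analytic subset of dimension one. On it, $V$ multiplies $s$ by a non-unit, so only $s=0$ is periodic.
\end{para}

\begin{para}
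The following points are not treated in this paper.

(1) We do not prove a Lefschetz formula for $V$, which is the second half of the question in \cite{AY}.

(2) The space $M$ is seminormal by construction. It does not record non-reduced deformation rings.

(3) We prove neither that the $F$-isocrystals are Zariski dense in $M$, nor that the Frobenius pull-back in \ref{main2} (2) can be omitted for non-convergent $E$.
\end{para}

\begin{thebibliography}{DGS}

\bibitem[AY]{AY} T. Abe, H. Yu, A Lefschetz fixed-point formula for moduli of isocrystals, arXiv:2612.37293.

\bibitem[Al]{Al} J. Alper, Adequate moduli spaces and geometrically reductive group schemes, Algebr. Geom. 1 (2014).

\bibitem[An]{An} G. Anderson, An elementary approach to $L$-functions mod $p$, J. Number Theory 80 (2000).

\bibitem[Ba]{Ba} H. Bass, Big projective modules are free, Illinois J. Math. 7 (1963).

\bibitem[Be]{Be} P. Berthelot, $\mathcal D$-modules arithm\'etiques II. Descente par Frobenius, M\'em. Soc. Math. Fr. 81 (2000).

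\bibitem[Bh]{Bh} B. Bhatt, Crystals and Chern classes, arXiv:2310.00676.

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, Formal and rigid geometry II, Math. Ann. 296 (1993).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, Formal and rigid geometry IV, Invent. Math. 119 (1995).

\bibitem[De]{De} P. Deligne, Comptage de faisceaux $l$-adiques, Ast\'erisque 369 (2015).

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto, F. Sullivan, An introduction to $G$-functions, Ann. of Math. Studies 133 (1994).

\bibitem[EG]{EG} H. Esnault, M. Groechenig, Rigid connections and $F$-isocrystals, Acta Math. 225 (2020).

\bibitem[ES]{ES} H. Esnault, A. Shiho, Convergent isocrystals on simply connected varieties, Ann. Inst. Fourier 68 (2018).

\bibitem[Fa]{Fa} N. Fakhruddin, Questions on self maps of algebraic varieties, J. Ramanujan Math. Soc. 18 (2003).

\bibitem[Ka]{Ka} K. Kato, Syntomic complexes of $F$-crystals and Tamagawa number conjecture in characteristic $p$, with an appendix by A. Ogus, preprint (2019).

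\bibitem[La1]{La1} A. Langer, Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004).

\bibitem[La2]{La2} A. Langer, Semistable modules over Lie algebroids in positive characteristic, Doc. Math. 19 (2014).

\bibitem[LP]{LP} C. Lazda, A. P\'al, A homotopy exact sequence for overconvergent isocrystals, arXiv:1704.07574.

\bibitem[Og]{Og} A. Ogus, $F$-isocrystals and de Rham cohomology II, Duke Math. J. 51 (1984).

\bibitem[OS]{OS} G. Oh, K. Shimizu, Moduli stacks of crystals and isocrystals, preprint (2025).

\bibitem[Po]{Po} B. Poonen, Bertini theorems over finite fields, Ann. of Math. 160 (2004).

\bibitem[vdP]{vdP} M. van der Put, The cohomology of Monsky and Washnitzer, M\'em. Soc. Math. Fr. 23 (1986).

\bibitem[SW]{SW} P. Scholze, J. Weinstein, Berkeley lectures on $p$-adic geometry, Ann. of Math. Studies 207 (2020).

\bibitem[SeW]{SeW} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IHES 61 (1985).

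\bibitem[Se]{Se} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, Publ. Math. IHES 12 (1962).

\bibitem[Si1]{Si1} C. Simpson, Higgs bundles and local systems, Publ. Math. IHES 75 (1992).

\bibitem[Si2]{Si2} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, Publ. Math. IHES 79 (1994).

\end{thebibliography}

\end{document}
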